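\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate,1]{label=(\roman*)}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ob}{ob}

\title{Murphy's Law for Conformal Superintegrability in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H70; Secondary 14B07, 14C05, 13H10, 70H06}

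\begin{document}

\begin{abstract}
Abundant second order conformally superintegrable systems in dimension $n$ are classified by a quadratic equation on a harmonic cubic form in $n$ variables. We determine which singularities the resulting complex classification space can have. Every singularity defined over $\Q$ occurs on it, up to a smooth factor, in every sufficiently large dimension. The same holds for properly superintegrable systems on flat space and on the sphere.

The proof attaches to a regular surface with very ample canonical bundle a finite Gorenstein algebra whose deformation space has the same singularity type as that of the surface. It therefore also establishes Murphy's law in characteristic zero for the Hilbert scheme of points, and even for its Gorenstein locus. For the Hilbert scheme of points the law was known up to retraction.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
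\tableofcontents

\section{Introduction}

A classification problem does not end when equations for its solutions have been found. The equations define a space, whose geometry governs how the classified objects deform and degenerate into each other. This space can be as regular as one could wish. Separation coordinates on the $n$-sphere, for instance, are classified by the smooth moduli space of real stable rational curves with $n+2$ marked points \cite{SV}. At the other extreme are moduli spaces on which every conceivable singularity occurs. Vakil \cite{Vakil} says that these satisfy \emph{Murphy's law}. The present paper decides where superintegrable systems belong.

\subsection{What does the classification space look like?}

A Hamiltonian $H=g^{ij}p_ip_j+V$ in dimension $n$ is second order superintegrable if it has $2n-1$ functionally independent integrals quadratic in the momenta. It is conformally superintegrable if their Poisson brackets with $H$ are only required to be multiples of $H$. A system is called \emph{abundant} if it has an $(n+2)$-parameter potential and the maximal number of linearly independent quadratic integrals compatible with this potential.

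Kress, Sch\"obel and Vollmer \cite{KSV24} show that, for $n\geqslant3$, an abundant system is determined up to conformal equivalence by the value of its structure tensor at one point. The values that occur are the harmonic cubic forms $\Psi$ with
\begin{equation}\label{eq:master}
	\bigl(g^{ab}\Psi_{bi[j}\Psi_{k]la}\bigr)_\circ=0,
\end{equation}
where the brackets antisymmetrise and $\circ$ takes the trace-free part. Abundant properly superintegrable systems on a space of constant curvature $\kappa$ correspond in the same way to cubic forms with
\begin{equation}\label{eq:master.kappa}
	g^{ab}\Psi_{bi[j}\Psi_{k]la}=-\kappa\,g_{i[j}g_{k]l},
\end{equation}
see \cite{KSV23}. As is customary in the classification theory, we work over $\C$. We denote the affine schemes defined by \eqref{eq:master} and \eqref{eq:master.kappa} by $\M_n$ and $\M_n^\kappa$, and call them the \emph{classification spaces}.

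The programme of \cite{KSV23,KSV24} is to classify superintegrable systems by understanding these spaces. It is guided by the analogy with separation coordinates, and by the hope that equations this simple have a manageable solution. \emph{We show that, as the dimension grows, they are locally as complicated as arbitrary polynomial equations with rational coefficients.}

\subsection{State of the art}

The classification varieties are understood for the Euclidean plane \cite{KS} and in dimension three \cite{KKM,CK}, where \eqref{eq:master} is void. In higher dimensions the structure equations have been related to Frobenius structures \cite{V24,V25}, to affine hypersurfaces \cite{CV} and to tractor calculus \cite{GGK}. Examples have been built from semi-simple and nilpotent Frobenius structures \cite{V26}. We are not aware of earlier results on the singularities of $\M_n$ for large $n$.

The question leads to deformations of finite algebras, and hence to the Hilbert scheme of points. Building on Mn\"ev's universality theorem, Vakil \cite{Vakil} proved Murphy's law for many moduli spaces, among them those of surfaces, but the Hilbert scheme of points was left open. Erman \cite{Erman} truncated the cones over Vakil's surfaces and obtained the law for certain strata of it. Jelisiejew \cite{J20} proved that the Hilbert scheme of points on $\mathbb A^{16}$ satisfies the law \emph{up to retraction}, over $\mathbb Z$. This means that a prescribed singularity appears as a retract of the local structure, with no control on the transverse directions. Superintegrable systems only see the Gorenstein locus, on which non-reduced points have been found by Oszer \cite{Oszer}. To our knowledge, Murphy's law itself has not been established for the Hilbert scheme of points or for its Gorenstein locus.

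\subsection{First Main Result: Murphy's law for superintegrable systems}

Two pointed schemes have the same \emph{singularity type} if their completed local rings become isomorphic after adjoining finitely many power series variables to each.

\begin{theorem}\label{thm:A}
Let $Y$ be a scheme of finite type over $\Q$ and $y$ a complex point of $Y$. For all sufficiently large $n$, the classification space $\M_n$ has a point of the same singularity type as $(Y_\C,y)$. The same is true of $\M_n^\kappa$ for every $\kappa\in\C$.
\end{theorem}

Since $\M_n$ is itself defined over $\Q$, this is a complete description of the singularity types that occur on the spaces $\M_n$. Some consequences are collected in Corollary~\ref{cor:consequences}.

\subsection{Second Main Result: Murphy's law for Gorenstein algebras}

Theorem~\ref{thm:A} is deduced from a result of independent interest.

\begin{theorem}\label{thm:B}
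For $(Y,y)$ as above there is a graded Gorenstein $\C$-algebra $A$ with Hilbert function of the form $(1,a,b,a,1)$ whose deformation space, comprising graded and non-graded deformations, has the singularity type of $(Y_\C,y)$. The Hilbert scheme of points of $\mathbb A^a_\C$ has this singularity type at the point $\operatorname{Spec}A$ of its Gorenstein locus.
\end{theorem}

Like Erman, we start from the section ring of one of Vakil's surfaces. We encode its triple product in a quadrilinear form $f$. Like Jelisiejew, we then modify the algebra so as to remove unwanted deformations, in particular those of negative weight \cite{J19,J20}. The modification used here is new: we take the Kronecker product of $f$ with four copies of a general $4\times4\times4$ tensor, one for each triple of arguments. This leaves only the deformations of the surface and of the four tensors, together with terms of degree at most three in the dual socle generator. The last two kinds are unobstructed, which is why no retraction is needed.

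\section{Preliminaries}

All vector spaces, algebras and schemes are complex. The letter $B$ denotes a local Artinian $\C$-algebra with maximal ideal $\m$, and $E_B=E\otimes B$ for a vector space $E$. A \emph{small extension} is a surjection $B'\to B$ of such algebras with one-dimensional kernel $\C\eps$. In particular $\eps\m'=0$.

\subsection{Singularity types}

A morphism $\mathcal A\to\mathcal B$ of functors on local Artinian algebras is \emph{smooth} if
\[
	\mathcal A(B')\longrightarrow\mathcal A(B)\times_{\mathcal B(B)}\mathcal B(B')
\]
is surjective for every small extension. Let $\Def$ be the functor of flat deformations of a finite algebra or of a projective variety. It has a hull, and the ring of any prorepresentable functor that maps smoothly to $\Def$ is a power series ring over this hull \cite{Schl}. All these rings have the same singularity type, which we call the singularity type of $\Def$. By Artin approximation \cite{Artin}, our notion of singularity type agrees with the one defined through smooth morphisms in \cite{Vakil}.

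\begin{theorem}[{Vakil \cite[Main Theorem 1.1, M2a, and Section 4]{Vakil}}]\label{thm:Vakil}
For $(Y,y)$ as in Theorem~\ref{thm:A} there is a smooth connected projective surface $Z$, with very ample canonical bundle and $H^1(Z,\mathcal O_Z)=0$, such that $\Def_Z$ has the singularity type of $(Y_\C,y)$.
\end{theorem}

\subsection{Bilinear forms of constant rank}

Let $\beta$ be a $B$-bilinear form on $E_B\times E'_B$ whose reduction $\beta_0$ modulo $\m$ has finite rank. Let $K\subset E$ and $K'\subset E'$ be the kernels of $\beta_0$, and choose complements $N,N'$. Since $\beta$ is perfect on $N_B\times N'_B$, we have
\[
	E_B=N_B\oplus K_\beta,\qquad E'_B=N'_B\oplus K'_\beta,
\]
where $K_\beta$ and $K'_\beta$ are the annihilators of $N'_B$ and $N_B$. We say that $\beta$ has \emph{constant rank} if $\beta(K_\beta,K'_\beta)=0$. Equivalently, all its minors of size $\operatorname{rk}\beta_0+1$ vanish. In this case $K_\beta$ and $K'_\beta$ are the kernels of $\beta$. Orthogonal sums and tensor products of forms of constant rank have constant rank.

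Now let $B'\to B$ be a small extension and $\beta$ a form over $B'$ which has constant rank over $B$. A lift to $B'$ of a vector in $K$ or $K'$ is \emph{adapted} if its image over $B$ lies in the kernel.

\begin{lemma}\label{la:rank}
For adapted lifts $\tilde a,\tilde a'$ of $a\in K$ and $a'\in K'$, the value $\beta(\tilde a,\tilde a')=\eps\ob_\beta(a,a')$ depends only on $a$ and $a'$. The form $\beta$ has constant rank if and only if $\ob_\beta=0$. For a bilinear form $\gamma$ on $E\times E'$ we have $\ob_{\beta+\eps\gamma}=\ob_\beta+\gamma|_{K\times K'}$.
\end{lemma}
\begin{proof}
An adapted lift of $a$ differs from a lift in $K_\beta$ by an element of $\m'K_\beta+\eps E$. Such an element pairs to zero with every adapted lift of $a'$. The same holds with the two sides exchanged. The remaining claims follow by choosing the lifts in $K_\beta$ and $K'_\beta$.
\end{proof}

\subsection{Gorenstein algebras and functionals}

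A finite commutative unital algebra $A$ is \emph{Gorenstein} if it has a linear form $\theta$ for which $\theta(ab)$ is non-degenerate. Let $S=\Sym X$ be a polynomial ring and $F$ a linear form on $S$ such that $(a,b)\mapsto F(ab)$ has finite rank. The kernel of this bilinear form is an ideal $I$, and $A=S/I$ is Gorenstein. Set
\[
	\mathcal H(B)=\{\Phi\colon S\to B\text{ linear}:\ \Phi\equiv F\bmod\m,\ \ \Phi(ab)\text{ has constant rank}\}.
\]
For $\Phi\in\mathcal H(B)$, the quotient $A_\Phi$ of $S_B$ by the kernel of $\Phi(ab)$ is a flat deformation of $A$.

\begin{lemma}\label{la:H}
The morphism $\mathcal H\to\Def_A$ is smooth. Two elements of $\mathcal H(B')$ with the same image in $\mathcal H(B)$ differ by $\eps G$, where $G(I^2)=0$.
\end{lemma}
\begin{proof}
Let $A'$ be a deformation over $B'$ lifting $A_\Phi$. Lift the map $X\to A_\Phi$ and the form $A_\Phi\to B$ to $A'$. By Nakayama's lemma, we obtain a surjection $S_{B'}\to A'$ and a non-degenerate form on $A'$. Their composition is the required lift of $\Phi$. The second claim follows from Lemma~\ref{la:rank}.
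\end{proof}

The affine substitutions $\chi\colon x\mapsto x+\varphi(x)+\ell(x)$, with $\varphi\in\End(X)\otimes\m$ and $\ell\in X^*\otimes\m$, act on $\mathcal H(B)$ by $\Phi\mapsto\Phi\circ\chi$. A substitution that is the identity modulo $\eps$ adds $\eps F\circ\partial$ to $\Phi$, where $\partial$ is a derivation of $S$ with $\partial X\subset X\oplus\C$. We call the functionals $F\circ\partial$ \emph{trivial}.

\subsection{Quadrilinear forms}\label{sec:quadrilinear}

Let $F$ be a quadrilinear form on $X_1\times X_2\times X_3\times X_4$. We call the positions $1,\dots,4$ \emph{slots}, and from now on $\{i,j,k,l\}=\{1,2,3,4\}$. The form $F$ is \emph{concise} if it does not vanish identically when one argument is fixed at a non-zero value. Its three \emph{flattenings} are the induced bilinear forms on $(X_i\otimes X_j)\times(X_k\otimes X_l)$. Let
\[
	W_{ij}(F)\subset(X_i\otimes X_j)^*
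\]
be the span of the forms obtained from $F$ by fixing the arguments in the slots $k$ and $l$. This is the annihilator of the kernel of the flattening in $X_i\otimes X_j$.

\begin{definition}
A multilinear form with arguments $x\in X_i$ and $y\in X_j$, among others, is \emph{tied} in $(x,y)$ if fixing all other arguments always yields an element of $W_{ij}(F)$.
\end{definition}

Among the quadrilinear forms on $X_1\times\dots\times X_4$, let $\W_{ij}(F)$ consist of those tied in the slots $i$ and $j$. Let $\g_i(F)$ consist of those obtained from $F$ by applying an endomorphism to the $i$-th argument. Finally, put
\begin{equation}\label{eq:T}
	T(F)=(\W_{12}+\W_{34})\cap(\W_{13}+\W_{24})\cap(\W_{14}+\W_{23}).
\end{equation}
Note that $\g_i\subset\W_{jk}\cap\W_{jl}\cap\W_{kl}\subset T(F)$. A lift of $F$ to $B$ is \emph{flat} if its three flattenings have constant rank. By Lemma~\ref{la:rank}, if $F'$ is flat over $B'$, then $F'+\eps G$ is flat exactly if $G\in T(F)$.

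The \emph{Kronecker product} of two quadrilinear forms is their tensor product, taken slot by slot. Its spaces $W_{ij}$, $\W_{ij}$ and $\g_i$ are the tensor products of those of the factors. Intersections of such spaces can therefore be computed factor by factor. Kronecker products preserve conciseness and flatness.

\section{Cubic forms and Gorenstein algebras}

We first compare the classification spaces with deformation spaces of algebras. For constant curvature, the link between the structure equations and associativity is due to Vollmer \cite{V24,V25}. For the conformal equation we need a version that is valid over Artinian rings, and we include its elementary proof. Related descriptions of Gorenstein algebras of dimension $n+2$ by quadrics in $n+1$ variables go back to \cite{CE}.

Let $V=\C^n$, $n\geqslant3$, with inner product $g$. For a cubic form $\Psi$ define $\Psi_u\in\End V$ by $g(\Psi_uv,w)=\Psi(u,v,w)$. By the Ricci decomposition of curvature tensors, \eqref{eq:master} holds if and only if there is a symmetric bilinear form $\sigma$ such that
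\begin{equation}\label{eq:sigma}
	g(\Psi_uv,\Psi_wx)+\sigma(u,v)g(w,x)+g(u,v)\sigma(w,x)\quad\text{is totally symmetric}.
\end{equation}
The form $\sigma$ is then unique. We also regard it as an endomorphism of $V$.

Let $E=\C e\oplus V\oplus\C s$, with the inner product extending $g$ for which $e$ and $s$ are null, orthogonal to $V$, and satisfy $\langle e,s\rangle=1$. A \emph{Frobenius structure} on $E_B$ is a commutative associative product with unit $e$ and $\langle ab,c\rangle=\langle a,bc\rangle$.

\begin{lemma}\label{la:Frobenius}
The formula $\Psi(u,v,w)=\langle uv,w\rangle$ defines a bijection between Frobenius structures on $E_B$ and cubic forms on $V_B$, not necessarily harmonic, that satisfy \eqref{eq:master}.
\end{lemma}
\begin{proof}
In a Frobenius structure, the multiplication $M_u$ by $u\in V_B$ has the form
\begin{equation}\label{eq:M}
	M_ue=u,\qquad M_uv=\Psi_uv+\sigma(u,v)e+g(u,v)s,\qquad M_us=\sigma u+c(u)e,
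\end{equation}
with $\sigma$ symmetric and $c$ linear. The expression \eqref{eq:sigma} equals $\langle uv,wx\rangle$, so it is totally symmetric.

Conversely, assume \eqref{eq:sigma} and define self-adjoint operators $M_u$ by \eqref{eq:M}, with $c$ arbitrary for the moment. The commutator $[M_u,M_v]$ is skew and annihilates $e$. By \eqref{eq:sigma}, it vanishes as a bilinear form on $V_B\times V_B$. Hence
\[
	[M_u,M_v]\,a=\langle\eta(u,v),a\rangle e-\langle e,a\rangle\eta(u,v)
\]
for some $\eta\colon\Lambda^2V_B\to V_B$. For $y\in V_B$, the $V$-component of $[M_w,[M_u,M_v]]y$ is $g(\eta(u,v),y)w+g(w,y)\eta(u,v)$. The Jacobi identity therefore gives
\[
	w\cdot\eta(u,v)+u\cdot\eta(v,w)+v\cdot\eta(w,u)=0\quad\text{in }\Sym^2V_B.
\]
The Koszul complex $\Hom(\Lambda^\bullet V,\Sym V)$ is exact in degree $2<n$. So $\eta(u,v)=c'(u)v-c'(v)u$ for a unique linear form $c'$. Replacing $c$ by $c-c'$ makes $\eta$ vanish, and no other choice of $c$ does.

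The operators $M_u$ now generate a commutative algebra of self-adjoint operators with cyclic vector $e$. Evaluation at $e$ identifies this algebra with $E_B$. This yields the unique Frobenius structure inducing $\Psi$.
\end{proof}

\begin{proposition}\label{prop:transfer}
Let $A$ be a finite Gorenstein algebra and $n\geqslant\max(\dim A,3)$. Then each of the schemes $\M_n$ and $\M_n^\kappa$ has a point of the same singularity type as $\Def_A$.
\end{proposition}
\begin{proof}
Idempotents lift uniquely, so $\Def_{A\times\C}=\Def_A$. We may thus enlarge $A$ to any dimension we need. A linear form $\theta$ on $A$ is non-degenerate if it does not vanish on any of the finitely many minimal ideals. Consequently $\theta(1)$ can be prescribed.

Take $\dim A=n+2$ and $\theta(1)=0$. By Witt's theorem there is an isometry $E\to A$ taking $e$ to $1$, which gives a Frobenius structure on $E$. We claim that the functor of its deformations maps smoothly to $\Def_A$. Let $A'$ be an algebra over $B'$ lifting a Frobenius structure on $E_B$. Lift the form $\langle e,\cdot\,\rangle$ to a form $\theta'$ on $A'$ with $\theta'(1)=\langle e,e\rangle$, and lift the given identification to a linear isomorphism $\iota\colon E_{B'}\to A'$ with $\iota(e)=1$. The pull-back of $\theta'(ab)$ is $\langle a,b\rangle+\eps\gamma(a,b)$, where $\gamma$ is symmetric and $\gamma(e,e)=0$. Taking a triangular part of $\gamma$ in a basis that starts with $e$, we can write
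\[
	\gamma(a,b)=\langle\delta a,b\rangle+\langle a,\delta b\rangle,\qquad\delta e=0.
\]
Then $\iota\circ(1-\eps\delta)$ is an isometry, which proves the claim.

By Lemma~\ref{la:Frobenius}, the scheme of all cubic forms satisfying \eqref{eq:master} has a point of the type of $\Def_A$. This scheme is $\M_n\times\C^n$. Indeed, adding $g_{ij}t_k+g_{jk}t_i+g_{ki}t_j$ to $\Psi_{ijk}$ changes $g^{ab}\Psi_{bij}\Psi_{kla}$ by a totally symmetric tensor and by terms containing $g$. Neither contributes to \eqref{eq:master}.

For $\kappa\ne0$, use $\C e\oplus V$ with $e\perp V$ and $\langle e,e\rangle=1/\kappa$ in place of $E$. Equation \eqref{eq:master.kappa} says that the product $uv=\Psi_uv+\kappa g(u,v)e$ with unit $e$ is associative. The argument above applies with $\dim A=n+1$ and $\theta(1)=1/\kappa$.

For $\kappa=0$, the equation says that $uv=\Psi_uv$ is associative. Take $\dim A=n$ and an isometry $V\cong A$. Every deformation of this product is again unital, because the unit lifts to an idempotent whose multiplication operator is invertible. The same argument applies, without the conditions $\iota(e)=1$, $\theta'(1)=\langle e,e\rangle$ and $\delta e=0$.
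\end{proof}

\section{The quadrilinear form of a surface}

Fix a surface $Z$ as in Theorem~\ref{thm:Vakil}. Let
\[
	L=K_Z^{\otimes6},\qquad R=\bigoplus_{d\geqslant0}R_d,\qquad R_d=H^0(Z,L^d).
\]
The ring $R$ is a domain. By the theorem of Ein and Lazarsfeld \cite[Theorem 1]{EL}, $L$ has property $N_2$. That is, $R$ is the quotient of $\Sym R_1$ by an ideal generated by quadrics, and the syzygies of these quadrics are generated by linear ones. Moreover $H^1(Z,L^d)=0$ for all $d\geqslant0$, by hypothesis and by Kodaira vanishing.

Put $V_1=V_2=V_3=R_1$ and $V_4=R_3^*$, and define the concise quadrilinear form
\[
	f(u,v,w,\xi)=\xi(uvw).
\]
We identify quadrilinear forms on $V_1\times\dots\times V_4$ with trilinear maps $R_1^3\to R_3$, and call them \emph{symmetric} if these maps are. With respect to $f$, a form is tied in two of the first three slots if it depends only on the product of these two arguments in $R_2$. It is tied in $(w,\xi)$ if it equals $\xi(wr)$, where $r\in R_2$ depends on the remaining arguments.

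\subsection{Symmetric deformations}

Let $\mathcal F(B)$ be the set of symmetric flat lifts of $f$ to $B$. The functor $\mathcal F$ is prorepresented by the completion of a determinantal scheme.

\begin{proposition}\label{prop:surface}
There is a smooth morphism $\mathcal F\to\Def_Z$.
\end{proposition}
\begin{proof}
Let $f_B\in\mathcal F(B)$. The kernel of its flattening gives a direct summand $Q_2\subset(\Sym^2R_1)_B$, which lifts the space of quadrics defining $R$. The kernel $Q_3$ of $f_B\colon(\Sym^3R_1)_B\to(R_3)_B$ is a direct summand as well, and it contains $R_1Q_2$. By Nakayama's lemma $Q_3=R_1Q_2$. Hence $R_1\otimes Q_2\to Q_3$ is a surjection of free modules, and every linear syzygy lifts. Since these generate all syzygies, the algebra $\mathcal R=(\Sym R_1)_B/(Q_2)$ is flat over $B$. We map $f_B$ to the deformation $Z_B=\operatorname{Proj}\mathcal R$.

Let $Z'$ be a lift of $Z_B$ to $B'$. As $H^1(Z,\mathcal O_Z)=0$, the bundle $\mathcal O(1)$ on $Z_B$ is isomorphic to the sixth power of the relative canonical bundle. It therefore lifts to a bundle $L'$ on $Z'$. Since $H^1(Z,L^d)=0$, the algebra $\mathcal R'=\bigoplus H^0(Z',L'^d)$ is flat over $B'$, and it reduces to $\mathcal R$.

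Lift the identifications of $\mathcal R_1$ and $\mathcal R_3$ with $(R_1)_B$ and $(R_3)_B$. The triple product of $\mathcal R'$ then is a symmetric lift $f'$ of $f_B$. Its flattening is the composition of a surjection onto $\mathcal R'_2$ with the map $\mathcal R'_2\to\Hom(\mathcal R'_1,\mathcal R'_3)$, which is injective modulo $\m'$. So $f'$ is flat. The algebra built from $f'$ surjects onto $\mathcal R'$, and equals it because both are flat lifts of $\mathcal R$.
\end{proof}

\subsection{Tied forms}

\begin{lemma}\label{la:ties}
\begin{enumerate}
\item A trilinear form on $V_j\times V_k\times V_l$ that is tied in the slots $(j,l)$ and $(k,l)$ arises from $f$ by fixing the $i$-th argument. In particular $\W_{jl}(f)\cap\W_{kl}(f)=\g_i(f)$.
\item $\W_{il}(f)\cap\W_{jl}(f)\cap\W_{kl}(f)=\C f$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $i=4$, the form is symmetric and annihilates the multiples of the quadrics defining $R$. So it lies in $R_3^*=V_4$.

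If $l=4$, the form is a bilinear map $\gamma(v,w)=v\,a(w)=w\,b(v)$ with $a,b\colon R_1\to R_2$. Then $r=a(w)/w=b(v)/v$ is a rational section of $L$ that does not depend on $v$ and $w$. It is regular because $L$ has no base points. Hence $\gamma(v,w)=rvw$ with $r\in R_1$.

If $j=4$ or $k=4$, the form is a symmetric bilinear map $\gamma(v,w)=v\,a(w)$, and the previous case applies.

(ii) By (i), the intersection lies in two of the spaces $\g_1(f)$, $\g_2(f)$, $\g_3(f)$. If $\varphi(u)vw=u\varphi'(v)w$ identically, then $\varphi(u)/u=\varphi'(v)/v$ is a regular function on $Z$, and hence constant.
\end{proof}

\subsection{All deformations can be symmetrised}

\begin{lemma}\label{la:symmetrise}
Let $f'$ be a flat lift to $B'$ of an element of $\mathcal F(B)$. Then $f'\in\mathcal F(B')+\eps\bigl(\g_2(f)+\g_3(f)\bigr)$.
\end{lemma}
\begin{proof}
Write $f'=\tilde f+\eps h$ with $\tilde f$ symmetric. The tensors $u\otimes v-v\otimes u$ are adapted lifts on which the flattening of $\tilde f$ vanishes identically. By Lemma~\ref{la:rank}, the antisymmetrisation of $h$ in two of the first three slots is therefore tied in the other two slots. Thus
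\begin{align*}
	h(u,v,w)-h(v,u,w)&=w\,c_3(u,v),\\
	h(u,v,w)-h(w,v,u)&=v\,c_2(u,w),\\
	h(u,v,w)-h(u,w,v)&=u\,c_1(v,w),
\end{align*}
with alternating maps $c_1,c_2,c_3\colon\Lambda^2R_1\to R_2$. Passing from $(u,v,w)$ to $(w,v,u)$ by three adjacent transpositions gives
\[
	w\,c_3(u,v)+u\,c_3(v,w)=v\,(c_2-c_1)(u,w).
\]
Setting $v=u$ shows that $c_2-c_1=c_3$. Hence $c=c_3$ satisfies
\begin{equation}\label{eq:cocycle}
	w\,c(u,v)+u\,c(v,w)+v\,c(w,u)=0.
\end{equation}
By symmetry, so does $c=c_1$.

Every solution of \eqref{eq:cocycle} has the form $c(u,v)=u\varphi(v)-v\varphi(u)$ with $\varphi\in\End R_1$. To see this, choose a basis $(x_\alpha)$ of $R_1$. The functions $c(x_\alpha,x_\beta)/x_\alpha x_\beta$ form a \v Cech cocycle for the cover of $Z$ by the affine sets $\{x_\alpha\ne0\}$. Since $H^1(Z,\mathcal O_Z)=0$, they equal $\rho_\beta-\rho_\alpha$ with $\rho_\alpha$ regular on $\{x_\alpha\ne0\}$. The section $\varphi(x_\alpha):=x_\alpha\rho_\alpha=x_\alpha\rho_\beta-c(x_\alpha,x_\beta)/x_\beta$ is regular on every chart, as required.

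Subtracting a form $u\varphi(v)w\in\g_2(f)$ from $h$, we can thus achieve $c_3=0$. Subtracting a form $uv\varphi'(w)\in\g_3(f)$ preserves this and achieves $c_1=0$. The resulting lift is symmetric, and it is flat because $\g_2,\g_3\subset T(f)$.
\end{proof}

\section{Rigidification}

\subsection{An auxiliary tensor}

For a trilinear form $t$ on $\C^4\times\C^4\times\C^4$, conciseness and ties are defined as in Section~\ref{sec:quadrilinear}, by adding a one-dimensional fourth slot.

\begin{lemma}\label{la:t}
A general trilinear form $t$ is concise and has the following properties.
\begin{enumerate}
\item Let $x,x'$ be arguments in one slot and $y$ an argument in another. A trilinear form in $(x,x',y)$ that is tied both in $(x,y)$ and in $(x',y)$ vanishes.
\item If $\varphi_1,\varphi_2,\varphi_3$ are trace-free and
\[
	t(\varphi_1x,y,z)+t(x,\varphi_2y,z)+t(x,y,\varphi_3z)=\lambda\,t(x,y,z),
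\]
then $\varphi_1=\varphi_2=\varphi_3=0$ and $\lambda=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conciseness is an open condition, and both properties are open among concise forms. It suffices to give a concise example for each.

(i) Take $t=\operatorname{tr}(xyz)$ on $2\times2$ matrices. By the symmetries of $t$ we may assume that $x,x'$ lie in the first slot and $y$ in the second. Being tied in $(x,y)$ means depending only on the product $xy$. Substitute rank one matrices $x=a\otimes\alpha$, $x'=a'\otimes\alpha'$ and $y=b\otimes\beta$. The form vanishes whenever $\alpha(b)=0$ or $\alpha'(b)=0$, so it is divisible by $\alpha(b)\alpha'(b)$. Since it is linear in $b$, it is zero.

(ii) Write $t(x,y,z)=x^TM(z)y$. The matrices of rank at most two have codimension four. By Bertini's theorem, $q=\det M(z)$ therefore defines a smooth quartic surface for general $t$. In particular, $q$ is irreducible. The hypothesis reads
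\[
	\varphi_1^TM(z)+M(z)\varphi_2+M(\varphi_3z)=\lambda M(z).
\]
Multiplying by $M(z)^{-1}$ and taking the trace shows that the derivative of $q$ along $\varphi_3z$ is $4\lambda q$. By Euler's identity, $(\varphi_3-\lambda)z$ is a linear syzygy of the partial derivatives of $q$. These form a regular sequence of cubics, so $\varphi_3=\lambda$, and both vanish because $\varphi_3$ is trace-free.

Now $M(z)\varphi_2=-\varphi_1^TM(z)$, so $\varphi_2$ and $-\varphi_1^T$ are conjugate. Every $M(z)$ maps an eigenspace of $\varphi_2$ into the corresponding eigenspace of $-\varphi_1^T$, which has the same dimension. As $q$ is irreducible, this eigenspace is all of $\C^4$. Hence $\varphi_1$ and $\varphi_2$ are scalar, and therefore zero.
\end{proof}

Borrowing a word from quantum information theory, we refer to property (i) as \emph{monogamy}.

Fix such a $t$. For $l=1,\dots,4$, let $t_l$ be the quadrilinear form whose $l$-th slot is $\C$ and which equals $t$ on the other three slots. Let $\mathcal T_l$ be the space of all quadrilinear forms of this format. For $i\ne l$, let $\mathcal T_l^i$ consist of the forms obtained from $t_l$ by applying a trace-free endomorphism in the slot $i$. By Lemma~\ref{la:t}(ii) there is a decomposition
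\begin{equation}\label{eq:decomposition}
	\mathcal T_l=\mathcal T_l^0\oplus\mathcal T_l^i\oplus\mathcal T_l^j\oplus\mathcal T_l^k\oplus\mathcal T_l^\infty,\qquad\mathcal T_l^0=\C t_l,
\end{equation}
where $\mathcal T_l^\infty$ is any complement of the first four summands. Conciseness shows that $W_{il}(t_l)$ is the whole space of bilinear forms. Together with the definition of $W_{jk}$, this gives
\begin{equation}\label{eq:Wt}
	\W_{il}(t_l)=\mathcal T_l,\qquad\W_{jk}(t_l)=\g_i(t_l)=\mathcal T_l^0\oplus\mathcal T_l^i.
\end{equation}

\subsection{The rigidified form}

We define the Kronecker products
\begin{equation}\label{eq:F}
	D=t_1\otimes t_2\otimes t_3\otimes t_4,\qquad F=f\otimes D.
\end{equation}
Thus $F$ is a concise quadrilinear form on the spaces $X_i=V_i\otimes(\C^4)^{\otimes3}$. From now on, ties refer to $F$ unless stated otherwise.

\begin{lemma}\label{la:F}
\begin{enumerate}
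\item A trilinear form in $x,x'\in X_i$ and $y\in X_j$ that is tied in $(x,y)$ and in $(x',y)$ vanishes.
\item A trilinear form on $X_i\times X_j\times X_k$ that is tied in all three pairs arises from $F$ by fixing the $l$-th argument.
\item A quadrilinear form on $X_1\times\dots\times X_4$ that is tied in all six pairs is a multiple of $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
We compute the intersections factor by factor. In (i), the intersection is zero in the factor $t_k$, by monogamy. For the factor $f$, statements (ii) and (iii) follow from Lemma~\ref{la:ties}. Statement (ii) for $t_l$, and statement (iii) for each of $t_1,\dots,t_4$, follow from \eqref{eq:decomposition} and \eqref{eq:Wt}. Statement (ii) for $t_i$, $t_j$ and $t_k$ is the definition of $W_{jk}$, $W_{ik}$ and $W_{ij}$, respectively.
\end{proof}

Let $\Delta$ be the space of first order variations of the factors of $D$. It is spanned by the products $t_1\otimes\dots\otimes t_4$ in which one factor $t_l$ is replaced by an arbitrary element of $\mathcal T_l$.

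\begin{proposition}\label{prop:T}
$T(F)\subset T(f)\otimes D+f\otimes\Delta+\g_1(F)+\dots+\g_4(F)$.
\end{proposition}
\begin{proof}
By \eqref{eq:decomposition}, the space of quadrilinear forms splits into blocks
\[
	(V_1\otimes\dots\otimes V_4)^*\otimes\mathcal T^\tau,\qquad\mathcal T^\tau=\mathcal T_1^{\tau_1}\otimes\dots\otimes\mathcal T_4^{\tau_4}.
\]
Call a pair $\{k,l\}$ \emph{good} for $\tau$ if $\tau_k\in\{0,l\}$ and $\tau_l\in\{0,k\}$. By \eqref{eq:Wt}, the space $\W_{ij}(F)$ is the direct sum of the spaces $\W_{ij}(f)\otimes\mathcal T^\tau$ over those $\tau$ for which $\{k,l\}$ is good. Hence $T(F)$ is the direct sum of spaces $T^\tau\otimes\mathcal T^\tau$. Here $T^\tau$ is given by \eqref{eq:T} for $f$, with $\W_{ij}(f)$ replaced by zero whenever $\{k,l\}$ is not good. There are three cases.

If $\tau=0$, the block is $T(f)\otimes D$.

Suppose that exactly one entry $\tau_l$ is non-zero. If $\tau_l=\infty$, no pair containing $l$ is good. So $T^\tau\subset\W_{il}(f)\cap\W_{jl}(f)\cap\W_{kl}(f)=\C f$ by Lemma~\ref{la:ties}(ii), and the block lies in $f\otimes\Delta$. If $\tau_l=i$, the pairs $\{j,l\}$ and $\{k,l\}$ are not good. So $T^\tau\subset\W_{jl}(f)\cap\W_{kl}(f)=\g_i(f)$ by Lemma~\ref{la:ties}(i), and the block lies in $\g_i(F)$.

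Suppose that at least two entries are non-zero and that $T^\tau\ne0$. Each of the three partitions of the slots into two pairs must contain a good pair. Three such pairs form a triangle or a star. An index that lies in two good pairs has entry zero, so a triangle would leave at most one non-zero entry. Hence they form a star, with centre $i$ say. Then $\tau_i=0$ and $\tau_j,\tau_k,\tau_l\in\{0,i\}$. At least two of these entries equal $i$, so none of $\{j,k\}$, $\{j,l\}$, $\{k,l\}$ is good. It follows that $T^\tau\subset\W_{jk}(f)\cap\W_{jl}(f)\cap\W_{kl}(f)=\g_i(f)$, and the block lies in $\g_i(F)$.
\end{proof}

\section{Deformations of the apolar algebra}

Let $X=X_1\oplus\dots\oplus X_4$ and $S=\Sym X$, with its grading by $\mathbb Z^4$. We write $S_d$ for the part of total degree $d$. Regard $F$ as a linear form on $S$ supported in multidegree $(1,1,1,1)$. Let $I$ be the kernel of $F(ab)$ and
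\[
	A=S/I.
\]
The ideal $I$ is multigraded. It contains no linear forms, because $F$ is concise. So $A$ is a graded Gorenstein algebra with Hilbert function $(1,a,b,a,1)$, where $a=\dim X$. In degree two, $I$ is the sum of the spaces $\Sym^2X_i$ and of the kernels $I_{ij}\subset X_iX_j$ of the flattenings.

\subsection{First order deformations}

\begin{proposition}\label{prop:tangent}
A linear form $G$ on $S$ with $G(I^2)=0$ is the sum of a trivial functional, a functional supported in degrees at most three, and an element of $T(f)\otimes D+f\otimes\Delta$.
\end{proposition}
\begin{proof}
Each multihomogeneous component of $G$ annihilates $I^2$. The ideal $I^2$ contains $\Sym^2X_i\cdot\Sym^2X_j$, also for equal indices. So in the multidegree of a non-zero component at most one entry exceeds one, and no entry exceeds three. There are finitely many such multidegrees, and we may assume that $G$ is concentrated in one of them, of total degree at least four. We view $G$ as a multilinear form, symmetric in arguments from the same slot. Up to a permutation of the slots there are four cases.

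\smallskip\noindent\emph{Multidegree $(1,1,1,1)$.} Annihilating the products $I_{ij}I_{kl}$ means that $G\in T(F)$. Since the elements of $\g_i(F)$ are trivial, Proposition~\ref{prop:T} gives the claim.

\smallskip\noindent\emph{Multidegree $(3,1,*,*)$.} The form $G(x,x',x'',y,\dots)$ annihilates the multiples of $\Sym^2X_1\cdot I_{12}$. So it is tied in $(x,y)$, and by symmetry in $(x',y)$. It vanishes by Lemma~\ref{la:F}(i).

\smallskip\noindent\emph{Multidegree $(2,1,1,0)$.} Among all quadrilinear forms in $x,x'\in X_1$, $y\in X_2$ and $z\in X_3$, let $U$, $U'$, $P$, $P'$ and $Q$ be the subspaces of those tied in $(x,y)$, $(x',y)$, $(x,z)$, $(x',z)$ and $(y,z)$, respectively. As $G$ annihilates $\Sym^2X_1\cdot I_{23}$ and $I_{12}I_{13}$, and is symmetric in $(x,x')$, we have
\[
	G\in Q\cap(U+P')\cap(U'+P).
\]
The ambient space and the five subspaces are tensor products of five factors, belonging to $f,t_1,\dots,t_4$. Consider the factor belonging to $t_3$. There $P$, $P'$ and $Q$ impose no condition, since $W_{13}(t_3)$ and $W_{23}(t_3)$ are the whole spaces. The subspaces $u$ and $u'$ that define $U$ and $U'$ intersect trivially, by monogamy. So this factor splits as $u\oplus u'\oplus u''$. In the same way, the factor belonging to $t_2$ splits as $p\oplus p'\oplus p''$, where $p$ and $p'$ define $P$ and $P'$, while $U$, $U'$ and $Q$ impose no condition.

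This decomposes the ambient space into nine blocks, and each of the five subspaces is the sum of its intersections with them. The space $U+P'$ only meets blocks involving $u$ or $p'$, and $U'+P$ only meets blocks involving $u'$ or $p$. Hence $G$ lies in the blocks $(u,p)$ and $(u',p')$, and
\begin{equation}\label{eq:split}
	G=\gamma+\gamma',\qquad\gamma\in U\cap P\cap Q,\qquad\gamma'\in U'\cap P'\cap Q.
\end{equation}
Since $U\cap U'=0$, this decomposition is unique, so $\gamma'$ arises from $\gamma$ by exchanging $x$ and $x'$. By Lemma~\ref{la:F}(ii), $\gamma=F(x,y,z,\varphi x')$ for a linear map $\varphi\colon X_1\to X_4$. Thus $G=F\circ\partial$, where the derivation $\partial$ is $\varphi$ on $X_1$ and zero on the other slots.

\smallskip\noindent\emph{Multidegree $(2,1,1,1)$.} Write the form as $G(x,x',y,z,w)$. Fixing any one of $y$, $z$, $w$ gives a form of the previous type that annihilates $I^2$. So \eqref{eq:split} yields three decompositions $G=\gamma+\gamma'$. In them, $\gamma$ is tied in all pairs from $\{x,y,z\}$, from $\{x,y,w\}$ and from $\{x,z,w\}$, respectively, and $\gamma'$ is obtained by exchanging $x$ and $x'$. Any two of these sets share a pair containing $x$, so the three decompositions coincide by Lemma~\ref{la:F}(i). Therefore $\gamma$ is tied in all six pairs from $\{x,y,z,w\}$. By Lemma~\ref{la:F}(iii), $\gamma=\ell(x')F(x,y,z,w)$ with $\ell\in X_1^*$. Thus $G=F\circ\partial$, where $\partial$ is $\ell$ on $X_1$ and zero on the other slots.
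\end{proof}

\subsection{Terms of lower degree are unobstructed}

\begin{lemma}\label{la:lower}
Let $F_B$ be a flat quadrilinear lift of $F$, and let $C\colon S\to\m$ be supported in degrees at most three. Then $\Phi=F_B+C$ lies in $\mathcal H(B)$. If $a\in(X_iX_j)_B$ lies in the kernel of a flattening of $F_B$, then $a-\nu(a)$ lies in the kernel of $\Phi$ for some $\nu(a)\in S_{\geqslant3}\otimes\m$.
\end{lemma}
\begin{proof}
Since $F$ is concise, there is a graded subspace $N\subset S_3\oplus S_4$ which $F$ pairs perfectly with $S_{\leqslant1}$. The bilinear form $\Phi(ab)$ is then perfect on $(S_{\leqslant1}\oplus N)_B$. For $a\in(S_{\geqslant2})_B$, let $\nu(a)\in N_B$ be the unique element such that $a-\nu(a)$ is orthogonal to $S_{\leqslant1}$. As $\Phi$ vanishes in degrees above four, $a-\nu(a)$ is also orthogonal to $N$. These elements span the orthogonal complement of $(S_{\leqslant1}\oplus N)_B$. On this complement
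\[
	\Phi\bigl((a-\nu(a))(b-\nu(b))\bigr)=F_B(a_2b_2),
\]
where $a_2$ and $b_2$ are the components of degree two. The right hand side has constant rank because the three flattenings do. This proves both claims, since $\nu(a)\equiv0\bmod\m$ when $a$ has degree two.
\end{proof}

\subsection{The deformation space}

Let $\mathcal P(B)$ be the set of the following data:
\begin{itemize}
\item an element $f_B\in\mathcal F(B)$;
\item arbitrary lifts of $t_1,\dots,t_4$ to $B$, whose Kronecker product we denote by $D_B$;
\item a functional $C\colon S\to\m$ supported in degrees at most three;
\item an affine substitution $\chi$.
\end{itemize}
Thus $\mathcal P$ is the product of $\mathcal F$ with a formal affine space. The flattenings of $t_l$ have maximal rank, so every lift of $t_l$ is flat. Hence $f_B\otimes D_B$ is flat, and Lemma~\ref{la:lower} defines a morphism
\[
	\mathcal P\longrightarrow\mathcal H,\qquad(f_B,D_B,C,\chi)\longmapsto(f_B\otimes D_B+C)\circ\chi.
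\]

\begin{theorem}\label{thm:smooth}
The morphism $\mathcal P\to\mathcal H$ is smooth. Consequently, $\Def_A$ and $\Def_Z$ have the same singularity type.
\end{theorem}
\begin{proof}
Let $B'\to B$ be a small extension, and let $\Phi'\in\mathcal H(B')$ lift the image of a point of $\mathcal P(B)$. After lifting $\chi$ and composing with its inverse, we may assume that $\Phi'$ lifts $\Phi=f_B\otimes D_B+C$. Choose lifts to $B'$ of the four factors of $D_B$, with product $D'$, and a lift $C'$ of $C$ supported in degrees at most three.

We first show that $f_B$ has a flat lift. Choose vectors $e_i\in(\C^4)^{\otimes3}$ with $D(e_1,\dots,e_4)\ne0$, and define
\[
	f'(v_1,\dots,v_4)=\frac{\Phi'\bigl((v_1\otimes e_1)\cdots(v_4\otimes e_4)\bigr)}{D'(e_1,\dots,e_4)}.
\]
This is a lift of $f_B$. Let $r\in(V_i\otimes V_j)_{B'}$ and $r'\in(V_k\otimes V_l)_{B'}$ be adapted lifts for a flattening of $f'$. Consider the quadrics $a=r\otimes e_i\otimes e_j$ and $a'=r'\otimes e_k\otimes e_l$ in $S_{B'}$. Over $B$ they lie in the kernels of a flattening of $f_B\otimes D_B$. By Lemma~\ref{la:lower}, there are $\nu,\nu'\in S_{\geqslant3}\otimes\m'$ such that $a-\nu$ and $a'-\nu'$ are adapted lifts for $\Phi'$. Lemma~\ref{la:rank} gives
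\[
	\Phi'\bigl((a-\nu)(a'-\nu')\bigr)=0.
\]
In degrees above four, $\Phi'$ takes values in $\C\eps$. Since $\eps\m'=0$, all terms involving $\nu$ or $\nu'$ vanish. So $\Phi'(aa')=0$, which means $f'(r,r')=0$. By Lemma~\ref{la:rank}, $f'$ is flat.

Now $f'\otimes D'+C'$ lies in $\mathcal H(B')$ by Lemma~\ref{la:lower}, and it agrees with $\Phi'$ over $B$. By Lemma~\ref{la:H}, the difference is $\eps G$ with $G(I^2)=0$. Decompose $G$ according to Proposition~\ref{prop:tangent}. We absorb the trivial part into an affine substitution, the part of low degree into $C'$, the part in $f\otimes\Delta$ into the factors of $D'$, and the part in $T(f)\otimes D$ into $f'$. The last step keeps $f'$ flat.

Finally, by Lemma~\ref{la:symmetrise}, $f'$ differs from an element of $\mathcal F(B')$ by an element of $\eps(\g_2(f)+\g_3(f))$. The corresponding change of $f'\otimes D'$ is trivial, and is absorbed into the substitution as well. None of these changes affects the data over $B$. We have thus lifted the given point to a point of $\mathcal P(B')$ with image $\Phi'$.

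The prorepresentable functor $\mathcal P$ therefore maps smoothly to $\Def_A$, by Lemma~\ref{la:H}. It also maps smoothly to $\Def_Z$, by Proposition~\ref{prop:surface}.
\end{proof}

\section{Application to the classification spaces}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Choose $Z$ by Theorem~\ref{thm:Vakil}, and let $A$ be the algebra of the form \eqref{eq:F}. By Theorem~\ref{thm:smooth}, $\Def_A$ has the singularity type of $(Y_\C,y)$. The completion of the Hilbert scheme at $\operatorname{Spec}A\subset\mathbb A^a$ maps smoothly to $\Def_A$, because generators of an algebra can always be lifted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Proposition~\ref{prop:transfer} to the algebra of Theorem~\ref{thm:B}.
\end{proof}

\begin{corollary}\label{cor:consequences}
Let $r\geqslant2$ and $\kappa\in\C$. For all sufficiently large $n$, the following hold for $\M_n$ and for $\M_n^\kappa$.
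\begin{enumerate}
\item There is an irreducible component that is nowhere reduced and has generic multiplicity $r$.
\item There is a structure tensor with a first order deformation that extends to a deformation over $\C[\tau]/(\tau^r)$, but not over $\C[\tau]/(\tau^{r+1})$.
\item The underlying reduced variety has a point with exactly $r$ analytic branches. It also has a point that is normal but not Cohen--Macaulay.
\end{enumerate}
More generally, every reduced singularity defined over $\Q$ occurs on the underlying reduced variety once $n$ is large enough.
\end{corollary}
\begin{proof}
For (i) and (ii), take $Y=\operatorname{Spec}\Q[x]/(x^r)$. Passing to the reduced scheme commutes with completion and with adjoining power series variables. This gives the last statement. For (iii), take $r$ concurrent lines and the normalised cone over an abelian surface defined over $\Q$, respectively.
\end{proof}

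\begin{remark}
The last statement shows that the phenomenon does not depend on the particular equations chosen to cut out the classification variety. Nor does it disappear on passing to the quotient stack by the orthogonal group, since the quotient map is smooth. The difficulty of classifying abundant systems in arbitrary dimension is therefore intrinsic.
\end{remark}

\begin{remark}
The dimension $n$ in Theorem~\ref{thm:A} depends on the singularity and is large. The same applies to the embedding dimension $a$ in Theorem~\ref{thm:B}. In this respect, and in being confined to characteristic zero, Theorem~\ref{thm:B} does not contain the result of \cite{J20}. Our theorems also make no claim about real systems of Riemannian signature. The smallest dimension in which $\M_n$ is non-reduced remains to be determined.
\end{remark}

\end{document}
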